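\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ara}{\operatorname{ara}}
\newcommand{\V}{{\mathrm V}}
\newcommand{\D}{{\mathrm D}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Counting equations in affine space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in characteristic zero, no algorithm computes the number of equations needed to define an algebraic subset of affine space. This remains true for edge ideals of graphs, for irreducible varieties, and for unions of linear subspaces of one fixed affine space. For unions of linear subspaces, the number cannot even be approximated within a certain constant factor. The main tool is a Mayer--Vietoris inequality for numbers of equations.
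\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
Suppose $k$ is a field and $I$ is an ideal of $k[x_1,\ldots,x_N]$. The {\em arithmetical rank} $\ara(I)$ is the least number of polynomials that generate an ideal with the same radical as $I$. In other words, it is the number of equations needed to define the zero set of $I$. Kronecker showed that $N+1$ equations always suffice, and Storch and Eisenbud--Evans lowered this to $N$ (see \cite{EisenbudEvans,LyubeznikBull}). This paper answers the question of whether $\ara(I)$ can be computed from generators of $I$.

Known computations match an explicit system of equations with a lower bound coming from local or \'etale cohomology; see \cite{BrunsSchwanzl} for determinantal ideals and \cite{BPW} for a recent example. In characteristic zero the bound given by local cohomology is computable \cite{Walther}. Squarefree monomial ideals have been studied especially closely. For these the local cohomology bound is the projective dimension of the quotient ring \cite{LyubeznikMonomial}. It is attained for Cohen--Macaulay ideals of height two \cite{Kimura} and for edge ideals of forests \cite{KimuraTerai}, but not in general \cite{Yan}. (The {\em edge ideal} of a graph is generated by the monomials $x_ix_j$, where $\{i,j\}$ runs through the edges.) One might hope that a finer combinatorial invariant gives the answer for all graphs. Our main result rules this out.

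In the following statement, ideals are specified by generators with rational coefficients, and the equations being counted have coefficients in $k$.

\begin{thmintro}[See Subsection \ref{ss:proof}]
\label{thmintro:main}
Suppose $k$ is a field of characteristic zero.
\begin{enumerate}[i)]
\item No algorithm computes the arithmetical rank of the edge ideal of a finite graph. More precisely, for every integer $C\geq 0$, no algorithm computes it with error at most $C$.
\item The same is true for geometrically prime ideals of polynomial rings.
\item For each fixed $N\geq 4536$, it is undecidable whether a finite union of linear subspaces of $\A^N$ can be defined by $N-3$ equations.
\item If $0\leq\epsilon<1/1511$, then no algorithm, given the ideal $I$ of a finite union of linear subspaces, returns an integer $a$ with $\ara(I)\leq a\leq(1+\epsilon)\ara(I)$.
\end{enumerate}
Statements \textup{(i)}, \textup{(iii)} and \textup{(iv)} also hold if the equations are required to be homogeneous.
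\end{thmintro}

We know of no earlier result of this kind for polynomial rings. One consequence is that the degrees needed in a shortest system of equations for an edge ideal admit no computable bound (Corollary \ref{cor:degrees}).

The proof attaches to a finite simplicial complex $\Delta$ of dimension $d$ and an integer $b$ a union $X_\Delta$ of linear subspaces of some $\A^N$, which we call a $b$-model of $\Delta$ (Definition \ref{defn:model}). The number of equations of $X_\Delta$ is then controlled by the topology of $\Delta$.

\begin{thmintro}[See Proposition \ref{prop:lower} and Theorem \ref{thm:upper}]
\label{thmintro:bounds}
Suppose $k$ has characteristic zero, $\Delta$ is connected, and $X_\Delta\subset\A^N$ is a $b$-model of $\Delta$ with $b\geq 2(d+1)g$ for some integer $g\geq1$.
\begin{enumerate}[i)]
\item If $\Delta$ is not simply connected, then $X_\Delta$ cannot be defined by fewer than $N-2$ equations.
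\item If $\Delta$ is a PL ball, then $X_\Delta$ is defined by $N-g$ homogeneous equations.
\end{enumerate}
\end{thmintro}

By a theorem of S.~P.~Novikov, no algorithm distinguishes these two cases. Point (i) follows at once from Hamm's local Lefschetz theorem \cite{Hamm}, and building singular varieties with prescribed fundamental group from a simplicial complex is a familiar idea; see \cite{Simpson,KapovichKollar}. The substance lies in (ii). It turns a contraction of $\Delta$, whose complexity has no computable bound, into equations in a number of variables that is fixed in advance. To do this we subdivide $\Delta$ until it becomes collapsible, and realize the subdivision by small linear spaces lying inside $X_\Delta$. We then assemble $X_\Delta$ one linear space at a time, using a gluing result that introduces neither new equations nor new variables. The determinant underlying the gluing result is adapted from one used by Barile \cite{Barile} and Barile--Terai \cite{BarileTerai} to attach a cone over a face of a simplicial complex; see also \cite{Kimura}.

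Two related questions are not settled here. Our varieties need many more equations than their codimension, so we do not determine whether set-theoretic complete intersections can be recognized. Also, our lower bound uses the topological fundamental group, and we make no claim about undecidability in positive characteristic.

\subsubsection*{Overview of contents}
Section \ref{s:gluing} contains the commutative algebra, which is elementary and valid over any infinite field. Section \ref{s:models} introduces the arrangements $X_\Delta$ and proves Theorem \ref{thmintro:bounds}. Section \ref{s:irreducible} replaces $X_\Delta$ by an irreducible variety satisfying the same bounds; it is needed only for Theorem \ref{thmintro:main}(ii). Section \ref{s:undecidability} recalls Novikov's theorem and deduces the main results.

\subsubsection*{Notation and preliminaries}
The coordinates of an affine space carry positive integer weights, which equal $1$ except in Sections \ref{s:gluing} and \ref{s:irreducible}. A {\em form} is a weighted homogeneous polynomial of positive degree; the zero polynomial counts as a form of any such degree. We write $\V(f_1,\ldots,f_m)$ for a zero set, with points taken in an algebraic closure of the base field, and $\D(u)$ for the complement of $\V(u)$. A {\em cone} is the zero set of a collection of forms, and $I(Z)$ is the radical ideal of a cone $Z$. We say that $Z$ is {\em defined in $W$ by $m$ forms} if $Z=W\cap\V(f_1,\ldots,f_m)$ for some forms $f_i$. This property persists when $m$ is increased.

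Simplicial complexes are finite, faces are identified with their sets of vertices, and $|\Delta|$ is the geometric realization of $\Delta$. An {\em elementary collapse} removes a nonempty face $\beta$ that is properly contained in exactly one face $\alpha$, together with $\alpha$. A complex is {\em collapsible} if elementary collapses reduce it to a vertex. For PL topology we refer to \cite{RourkeSanders}.

\section{Gluing equations}
\label{s:gluing}
In this section the base field $F$ is infinite. Subsection \ref{ss:determinant} shows how to combine equations valid on a hypersurface with equations valid on its complement. Subsection \ref{ss:unions} applies this repeatedly to bound the number of equations of a union.

\subsection{A hypersurface and its complement}
\label{ss:determinant}
\begin{lem}
\label{lem:determinant}
Suppose $Z\subset W$ are cones and $u$ is a form. Assume that $Z\cap\V(u)$ is defined in $W\cap\V(u)$ by $m$ forms, and that $Z\cap\D(u)$ is defined in $W\cap\D(u)$ by $m$ forms. Then $Z$ is defined in $W$ by $m+1$ forms.
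\end{lem}

\begin{proof}
If $m=0$ then $Z=W$, so assume $m\geq1$. We work in the coordinate ring of $W$. Write $G=(G_i)$ for the column of equations on $\V(u)$, and $z=(z_i)$ for the column of equations on $\D(u)$. A power of $G_i$ lies in $I(Z)+(u)$, so we may assume $G_i\in I(Z)$. After multiplying $z_i$ by $u$, we may assume $z_i\in I(Z)$ as well. Passing to powers, we arrange that the $z_i$ have a common degree $\delta$ divisible by $\deg u$.

The product $uG_i$ vanishes on $W\cap\V(z)$. Replacing the $G_i$ by powers, we may therefore assume that they have a common degree $\delta'\geq\delta$ divisible by $\deg u$, and that
\[
u^eG=Bz
\]
for some $e\geq0$ and some $m\times m$ matrix $B$ with homogeneous entries of degree $e\deg u+\delta'-\delta$. Put $a=(2\delta'-\delta)/\deg u\geq1$ and $A=\operatorname{diag}(G_1,\ldots,G_m)B$. The entries of $A$ lie in $I(Z)$ and have degree $(a+e)\deg u$. Hence
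\[
H_0=\det(A+u^{a+e}\mathrm{Id})-u^{m(a+e)},\qquad H_i=G_i^2+u^az_i\quad(1\leq i\leq m)
\]
are forms in $I(Z)$. They satisfy
\begin{equation}
\label{eqn:matrix}
u^e\,(H_1,\ldots,H_m)^{t}=(A+u^{a+e}\mathrm{Id})\,z.
\end{equation}

Consider a point of $W$ at which $H_0,\ldots,H_m$ vanish. If $u=0$ there, then $G=0$, and the point lies in $Z$. If $u\neq0$, then the equation $H_0=0$ shows that the matrix in \eqref{eqn:matrix} is invertible. Thus $z=0$, and again the point lies in $Z$.
\end{proof}

\subsection{Equations for a union}
\label{ss:unions}
The first part of the next lemma is the classical argument for Kronecker's bound.

\begin{lem}
\label{lem:normalform}
Suppose $X$ and $Y$ are cones in an affine space $U$, $s=\dim Y$, and $X$ is defined in $U$ by $h\geq s$ forms.
\begin{enumerate}[i)]
\item One has $X=\V(f_1,\ldots,f_h)$ for forms $f_i$ such that $f_{s+1},\ldots,f_h$ vanish on $Y$. In particular, taking $Y=U$, every cone in $U$ is defined by $\dim U$ forms.
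\item Assume that $X\cap Y$ is defined in $Y$ by $t$ forms and that $h\geq s+t$. Then there are forms $w_1,\ldots,w_t\in I(X)$ defining $X\cap Y$ in $Y$, such that $X$ is defined in $\V(w_1,\ldots,w_t)$ by $h-t$ forms.
\end{enumerate}
\end{lem}

\begin{proof}
Choose equations $f_1,\ldots,f_h$ for $X$ that have a common degree. Their restrictions $\bar f_i$ generate a graded subalgebra of $F[Y]$ of dimension at most $s$. Since $F$ is infinite, Noether normalization shows that, after an invertible linear change of the $f_i$, this subalgebra is finite over $F[\bar f_1,\ldots,\bar f_s]$. For $i>s$, choose a homogeneous polynomial $P_i$, monic in its last variable, with $P_i(\bar f_1,\ldots,\bar f_s,\bar f_i)=0$. Modulo $(f_1,\ldots,f_s)$, the form $P_i(f_1,\ldots,f_s,f_i)$ is a positive power of $f_i$. We may thus use it in place of $f_i$, which proves (i).

For (ii), take the $f_i$ as in (i), so that $f_1,\ldots,f_s$ define $X\cap Y$ in $Y$. Let $q_1,\ldots,q_t$ be forms defining $X\cap Y$ in $Y$. After replacing $q_j$ by a power, we have $\deg q_j=e_j\deg f_{s+j}$ for some $e_j\geq1$, and
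\[
q_j\equiv\sum_{i\leq s}c_{ji}f_i \pmod{I(Y)}
\]
with $c_{ji}$ homogeneous of degree $\deg q_j-\deg f_i$. Set $w_j=f_{s+j}^{e_j}+\sum_{i\leq s}c_{ji}f_i$. Then $w_j$ and $q_j$ agree on $Y$, and replacing each $f_{s+j}$ by $w_j$ does not change the zero set of the system.
\end{proof}

\begin{prop}
\label{prop:union}
Suppose $X$ and $Y$ are cones in an affine space $U$, and $w_1,\ldots,w_t\in I(X)$ are forms defining $X\cap Y$ in $Y$. Assume that $X$ is defined in $\V(w_1,\ldots,w_t)$ by $m$ forms, and that for each $j$ the set $Y\cap\D(w_j)$ is defined in $\D(w_j)$ by $m$ forms. Then $X\cup Y$ is defined in $U$ by $m+t$ forms.
\end{prop}

\begin{proof}
Put $W_j=\V(w_1,\ldots,w_j)$ and $Z_j=(X\cup Y)\cap W_j$. We show by descending induction on $j$ that $Z_j$ is defined in $W_j$ by $m+t-j$ forms. Since $Z_t=X$, this holds for $j=t$.

Assume it holds for some $j\geq1$. We have $Z_{j-1}\cap\V(w_j)=Z_j$. As $w_j$ vanishes on $X$, we also have $Z_{j-1}\cap\D(w_j)=Y\cap W_{j-1}\cap\D(w_j)$, and this set is defined in $W_{j-1}\cap\D(w_j)$ by $m\leq m+t-j$ forms. Lemma \ref{lem:determinant} gives the assertion for $j-1$.
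\end{proof}

For a cone $Z$ in a vector space $U$, let $\gamma(Z,U)$ be the largest integer $g$ such that $Z$ is defined in $U$ by $\dim U-g$ forms. In this notation we obtain the Mayer--Vietoris inequality mentioned in the abstract.

\begin{cor}
\label{cor:mv}
If $Z$ is a cone in a vector space $U$, and $\Sigma\subset U$ is a linear subspace with $\dim U\geq2\dim\Sigma$, then
\[
\gamma(Z\cup\Sigma,U)\geq\min\{\gamma(Z,U),\,\gamma(Z\cap\Sigma,\Sigma)\}.
\]
\end{cor}

\begin{proof}
Let $g$ be the minimum, and put $s=\dim\Sigma$, $h=\dim U-g$ and $t=s-g$. The hypothesis on dimensions says that $h\geq s+t$, so Lemma \ref{lem:normalform}(ii) applies to $Z$ and $\Sigma$. Since $\Sigma$ is defined by $\dim U-s=h-t$ linear forms, Proposition \ref{prop:union} applies with $m=h-t$.
\end{proof}

\section{Arrangements attached to simplicial complexes}
\label{s:models}
In this section we prove Theorem \ref{thmintro:bounds}. Subsection \ref{ss:models} defines the arrangements, Subsection \ref{ss:lower} gives the lower bound, and Subsection \ref{ss:upper} gives the upper bound. From now on all constructions take place over $F=\Q$. We fix a field $k$ of characteristic zero, and write $\ara(Z)$ for the number of polynomials with coefficients in $k$ needed to define $Z$ in its ambient affine space.

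\subsection{Models}
\label{ss:models}
\begin{defn}
\label{defn:model}
Suppose $\Delta$ is a simplicial complex of dimension $d$ and $b\geq1$. A {\em $b$-model} of $\Delta$ consists of a vector space $M$ of dimension $N\geq 2b(2^{d+1}-1)$, together with a $b$-dimensional subspace $B_\tau\subset M$ for each nonempty face $\tau$. We require that, for any two faces $\sigma$ and $\sigma'$, the sum of those $B_\tau$ with $\tau\subset\sigma$ or $\tau\subset\sigma'$ is direct. For a face $\sigma$ and a subcomplex $\Gamma\subset\Delta$ we put
\[
\Lambda_\sigma=\bigoplus_{\emptyset\neq\tau\subset\sigma}B_\tau,\qquad X_\Gamma=\bigcup_{\sigma\in\Gamma}\Lambda_\sigma.
\]
We also refer to $X_\Delta\subset M=\A^N$ as the model.
\end{defn}

Here $\Lambda_\emptyset=0$. We have $\Lambda_\sigma\cap\Lambda_{\sigma'}=\Lambda_{\sigma\cap\sigma'}$ and $\dim\Lambda_\sigma=b(2^{\#\sigma}-1)$. In particular,
\begin{equation}
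\label{eqn:room}
\dim M\geq2\dim\Lambda_\tau\ \text{ for all }\tau,\qquad \dim\Lambda_\sigma\geq2\dim\Lambda_\tau\ \text{ for }\tau\subsetneq\sigma.
\end{equation}

\begin{ex}[Coordinate models]
\label{ex:coordinate}
If $\Delta$ has at least $2(2^{d+1}-1)$ nonempty faces, we may take $M=\bigoplus_\tau B_\tau$ with $B_\tau=\Q^b$. Write $x_{\tau,i}$ for the coordinates. The ideal of $X_\Delta$ is generated by the monomials $x_{\tau_1,i_1}\cdots x_{\tau_n,i_n}$ for which $\tau_1\cup\cdots\cup\tau_n$ is not a face. Suppose that $\Delta$ is flag, i.e., that its minimal non-faces have two elements; barycentric subdivisions have this property. Then the ideal is generated by the products $x_{\tau,i}x_{\tau',j}$ with $\tau\cup\tau'\notin\Delta$, so it is the edge ideal of a graph.
\end{ex}

\begin{ex}[Models of fixed dimension]
\label{ex:generic}
Fix any $N\geq2b(2^{d+1}-1)$. Any $N$ distinct points of the moment curve $\{(1,\lambda,\ldots,\lambda^{N-1})\}$ in $\Q^N$ are linearly independent. We therefore obtain a $b$-model in $\A^N$ by letting the $B_\tau$ be spanned by pairwise disjoint sets of $b$ points on this curve. Here $N$ does not depend on the number of faces of $\Delta$.
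\end{ex}

\subsection{The lower bound}
\label{ss:lower}
We use the following theorem of Hamm \cite[\S1]{Hamm}. If a germ $(Z,0)\subset(\C^N,0)$ is the zero set of $h$ holomorphic functions, then its intersection with a small sphere about $0$ is $(N-h-2)$-connected. No hypothesis is made on the dimension or the singularities of $Z$. For a cone $Z$, write $Z^\circ=Z(\C)\setminus\{0\}$, with the classical topology.

\begin{lem}
\label{lem:hamm}
If $Z\subset\A^N$ is a cone and $Z^\circ$ retracts onto a connected polyhedron that is not simply connected, then $\ara(Z)\geq N-2$.
\end{lem}

\begin{proof}
Suppose $Z$ is defined by $N-3$ polynomials over $k$. The equality of radicals involves finitely many coefficients, and the field they generate embeds in $\C$. Thus $Z(\C)$ is defined by $N-3$ polynomials, and its intersection with a small sphere is simply connected. The action of the positive real numbers identifies $Z^\circ$ with the product of this intersection and a line. So every retract of $Z^\circ$ is simply connected, a contradiction.
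\end{proof}

\begin{prop}
\label{prop:lower}
For every model, $|\Delta|$ is a retract of $X_\Delta^\circ$. Consequently, if $\Delta$ is connected but not simply connected, then $\ara(X_\Delta)\geq N-2$.
\end{prop}

\begin{proof}
Choose a norm on each $B_\tau\otimes\C$, using the standard one in a coordinate model. Let $\hat\tau\in|\Delta|$ be the barycenter of $\tau$. For a nonzero complex point $x=\sum_{\tau\subset\sigma}x_\tau$ of $\Lambda_\sigma$, put
\begin{equation}
\label{eqn:retraction}
\rho_\Delta(x)=\frac{\sum_\tau\|x_\tau\|\,\hat\tau}{\sum_\tau\|x_\tau\|}\in|\sigma|.
\end{equation}
These maps agree on the intersections of the closed sets $\Lambda_\sigma^\circ$, and so define a continuous map $\rho_\Delta:X_\Delta^\circ\to|\Delta|$. Choose a unit vector $e_v\in B_{\{v\}}\otimes\C$ for each vertex $v$. Then $\sum\lambda_vv\mapsto\sum\lambda_ve_v$ is a section of $\rho_\Delta$. The last assertion follows from Lemma \ref{lem:hamm}.
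\end{proof}

\subsection{The upper bound}
\label{ss:upper}
Throughout this subsection, $\Delta$ is a PL ball of dimension $d$, $g\geq1$ is an integer, and we fix a $b$-model of $\Delta$ with $b\geq2(d+1)g$.

Adiprasito and Benedetti \cite{AdiprasitoBenedetti}, sharpening a theorem of Whitehead, proved that a complex which is PL homeomorphic to a collapsible complex becomes collapsible after finitely many barycentric subdivisions. Fix a collapsible iterated barycentric subdivision $K$ of $\Delta$. For a nonempty face $\sigma$ of $\Delta$, let $K_\sigma\subset K$ be the induced subdivision of $\sigma$. Barycentric subdivision preserves collapsibility, so each $K_\sigma$ is collapsible too. Nothing below depends on the size of $K$.

\begin{construction}
For a vertex $x$ of $K$, let $c(x)$ be the smallest face of $\Delta$ whose realization contains $x$. Choose a $g$-dimensional subspace $E_x\subset B_{c(x)}$ in such a way that, for each $\tau$, any $2(d+1)$ or fewer of the spaces $E_x$ with $c(x)=\tau$ are independent. Since $b\geq2(d+1)g$, it suffices to span these spaces by disjoint sets of points on a moment curve in $B_\tau$. For a face $\alpha$ of $K$ and a subcomplex $P\subset K$, put
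\[
E_\alpha=\sum_{x\in\alpha}E_x,\qquad S_P=\bigcup_{\alpha\in P}E_\alpha.
\]
Every face $\alpha$ of $K$ lies in some face $\sigma$ of $\Delta$, and then $E_\alpha\subset\Lambda_\sigma$. Thus $S_K\subset X_\Delta$.
\end{construction}

\begin{lem}
\label{lem:intersections}
The sums defining the $E_\alpha$ are direct, and $E_\alpha\cap E_\beta=E_{\alpha\cap\beta}$ for all faces $\alpha,\beta$ of $K$. Moreover, $S_K\cap\Lambda_\sigma=S_{K_\sigma}$ for every nonempty face $\sigma$ of $\Delta$.
\end{lem}

\begin{proof}
Choose faces $\sigma_0,\sigma_1$ of $\Delta$ with $\alpha\in K_{\sigma_0}$ and $\beta\in K_{\sigma_1}$. The spaces $B_\tau$ with $\tau\subset\sigma_0$ or $\tau\subset\sigma_1$ are independent, and $\alpha\cup\beta$ has at most $2(d+1)$ elements. So the spaces $E_x$ with $x\in\alpha\cup\beta$ are independent, which gives the first two assertions.

Now work in the direct sum of the $B_\tau$ with $\tau\subset\sigma_0$ or $\tau\subset\sigma$. Comparing components shows that $E_\alpha\cap\Lambda_\sigma=E_{\alpha'}$, where $\alpha'=\{x\in\alpha: c(x)\subset\sigma\}$. The face $\alpha'$ belongs to $K_\sigma$, and it equals $\alpha$ if $\alpha\in K_\sigma$. Taking the union over $\alpha$ gives the last assertion.
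\end{proof}

\begin{lem}
\label{lem:collapsible}
If $P\subset K$ is collapsible, and $U\subset M$ is a subspace of dimension at least $b$ containing $S_P$, then $\gamma(S_P,U)\geq g$.
\end{lem}

\begin{proof}
We use induction on the number of faces of $P$. If $P$ is a vertex, then $S_P$ is a linear space of dimension $g$ and the claim is clear. Otherwise, $P$ collapses onto a collapsible complex $P'$ by the removal of faces $\beta$ and $\alpha=\beta\cup\{o\}$. Then $S_P=S_{P'}\cup E_\alpha$. The faces of $\alpha$ that belong to $P'$ are those not containing $\beta$, so Lemma \ref{lem:intersections} gives
\[
S_{P'}\cap E_\alpha=\bigcup_{x\in\beta}E_{\alpha\setminus\{x\}}=\Big(\bigcup_{x\in\beta}E_{\beta\setminus\{x\}}\Big)\times E_o\ \subset\ E_\beta\times E_o.
\]
The first factor is a cone in $E_\beta$, and is defined there by $\dim E_\beta$ forms by Lemma \ref{lem:normalform}(i). Hence $\gamma(S_{P'}\cap E_\alpha,E_\alpha)\geq\dim E_o=g$. Since $2\dim E_\alpha\leq2(d+1)g\leq\dim U$, we conclude by Corollary \ref{cor:mv}.
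\end{proof}

\begin{thm}
\label{thm:upper}
If $\Delta$ is a PL ball of dimension $d$ and $b\geq2(d+1)g$, then every $b$-model $X_\Delta\subset\A^N$ is defined by $N-g$ forms with rational coefficients.
\end{thm}

\begin{proof}
Call a pair $(\Gamma,U)$ {\em admissible} if $\Gamma$ is a subcomplex of $\Delta$ and either $U=M$, or $U=\Lambda_\sigma$ for a nonempty face $\sigma$ with $\Gamma\subset\partial\sigma$. Here $\partial\sigma$ is the complex of proper faces of $\sigma$, and we allow $\Gamma=\{\emptyset\}$. We claim that
\begin{equation}
\label{eqn:claim}
\gamma\big((S_K\cap U)\cup X_\Gamma,\,U\big)\geq g
\end{equation}
for every admissible pair. Since $S_K\subset X_\Delta$, the pair $(\Delta,M)$ yields the theorem.

We argue by induction on the number of faces of $\Gamma$, for all $U$ at once. If $\Gamma=\{\emptyset\}$, the set in \eqref{eqn:claim} is $S_K$ or $S_{K_\sigma}$ by Lemma \ref{lem:intersections}, and Lemma \ref{lem:collapsible} applies.

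Otherwise, let $\tau$ be a maximal face of $\Gamma$. Put $\Gamma'=\Gamma\setminus\{\tau\}$ and $Z=(S_K\cap U)\cup X_{\Gamma'}$. The set in \eqref{eqn:claim} is $Z\cup\Lambda_\tau$, and by the maximality of $\tau$ we have
\[
Z\cap\Lambda_\tau=(S_K\cap\Lambda_\tau)\cup X_{\partial\tau}.
\]
The pairs $(\Gamma',U)$ and $(\partial\tau,\Lambda_\tau)$ are admissible, and their complexes have fewer faces than $\Gamma$. Thus $\gamma(Z,U)\geq g$ and $\gamma(Z\cap\Lambda_\tau,\Lambda_\tau)\geq g$. By \eqref{eqn:room} we have $\dim U\geq2\dim\Lambda_\tau$, so Corollary \ref{cor:mv} proves \eqref{eqn:claim}.
\end{proof}

\section{Irreducible varieties}
\label{s:irreducible}
In this section we embed $X_\Delta$ in an irreducible variety to which the same two bounds apply. The variety, constructed in Subsection \ref{ss:pinching}, is an affine space glued to itself along linear subspaces; compare the construction of irreducible varieties with prescribed fundamental group in \cite{Simpson}. The bounds are proved in Subsection \ref{ss:irreduciblebounds}.

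\subsection{Pinching an affine space}
\label{ss:pinching}
Suppose $\Delta$ is a connected PL $d$-manifold, possibly with boundary, having at least $2(2^{d+1}-1)$ nonempty faces. Fix $g\geq1$ and $b\geq2(d+1)g$.

\begin{construction}
\label{construction:pinching}
Choose a spanning tree in the dual graph of $\Delta$. Take one copy of each $d$-simplex of $\Delta$, and glue these copies along the $(d-1)$-faces that correspond to edges of the tree. The resulting complex $\Delta'$ is built from a simplex by repeatedly attaching a simplex along one boundary $(d-1)$-face, so it is a PL ball. It comes with a simplicial map $\varphi:\Delta'\to\Delta$ that is injective on each simplex and surjective on faces.

Let $X\subset M$ and $T\subset L$ be the coordinate $b$-models of $\Delta$ and $\Delta'$. Let $\nu:L\to M$ be the linear map that sends $B_\tau=\Q^b$ identically to $B_{\varphi(\tau)}=\Q^b$. It is injective on each component of $T$, and $\nu(T)=X$. Write $y_1,\ldots,y_s$ for the coordinates of $L$, and let $f_1,\ldots,f_p$ be monomials generating $I(T)$. By \eqref{eqn:room}, the codimension of $T$ is at least $s/2$, so $p\geq2$. Define
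\[
\pi=\big(\nu,\,(f_i)_i,\,(f_iy_j)_{i,j}\big):L\longrightarrow U:=M\times\A^p\times\A^{ps},
\]
and give each coordinate of $U$ the degree of the corresponding component of $\pi$ as its weight. Since $\pi^{-1}(0)=T\cap\ker\nu=\{0\}$, the map $\pi$ is finite. Its image $Y$ is thus a geometrically irreducible cone of dimension $s$. We set
\[
Y_\Delta=Y\times\{0\}\subset U\times\A^s=\A^{N'},
\]
where the last $s$ coordinates have weight $1$. The ideal of $Y_\Delta$ can be computed from $\Delta$ and $b$ by elimination.
\end{construction}

We regard $X$ as a subset of $M\times0\times0\subset U$, so that $X\subset Y$ and $\pi^{-1}(X)=T$. Because $y_j=f_iy_j/f_i$, the finite extension $\Q[Y]\subset\Q[L]$ becomes an equality after inverting any $f_i$. This has two consequences. First, $\pi$ is injective on $L\setminus T$. Second, the conductor of the extension contains a power of each $f_i$, and so
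\begin{equation}
\label{eqn:conductor}
I(T)^n\subset\Q[Y]\quad\text{for some }n\geq1.
\end{equation}

\subsection{Counting equations}
\label{ss:irreduciblebounds}
\begin{prop}
\label{prop:irreducible}
If $\Delta$ is not simply connected, then $\ara(Y_\Delta)\geq N'-2$. If $\Delta$ is a PL ball, then $\ara(Y_\Delta)\leq N'-g$.
\end{prop}

\begin{proof}
Formula \eqref{eqn:retraction} shows that $\rho_\Delta\circ\nu=|\varphi|\circ\rho_{\Delta'}$ on $T^\circ$. Since $|\Delta'|$ is a ball, Tietze's theorem extends $\rho_{\Delta'}$ to a continuous map $L^\circ\to|\Delta'|$. The composite of this extension with $|\varphi|$ is constant on the fibers of the proper surjection $\pi:L^\circ\to Y^\circ$. It therefore descends to a continuous map $Y^\circ\to|\Delta|$ extending $\rho_\Delta$. So $|\Delta|$ is a retract of $Y^\circ$, and the first assertion follows from Lemma \ref{lem:hamm}.

Now suppose $\Delta$ is a PL ball. By Theorem \ref{thm:upper}, the cone $X$ is defined in $M$ by $\dim M-g$ forms, hence in $U$ by $h=\dim U-g$ forms. By the same theorem, $T$ is defined in $L$ by $t=s-g$ forms. By \eqref{eqn:conductor}, powers of the latter belong to $\Q[Y]$, and they define $X$ in $Y$. As $\dim U\geq ps\geq2s$, we have $h\geq s+t$. Lemma \ref{lem:normalform}(ii) now provides forms $w_1,\ldots,w_t\in I(X)$ on $U$ that define $X$ in $Y$, such that $X$ is defined in $\V(w_1,\ldots,w_t)$ by $\dim U-s$ forms. Hence $X\times\{0\}$ is defined in $\V(w_1,\ldots,w_t)\times\A^s$ by $m:=\dim U$ forms.

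Fix $j$ and put $u=w_j$. Since $u\circ\pi\in I(T)$, it follows from \eqref{eqn:conductor} that $\Q[Y][1/u]=\Q[L][1/u]$. Lift $y_1,\ldots,y_s$ to homogeneous elements of degree $1$ in $\Q[U][1/u]$. They define a morphism $\ell:\D(u)\to L$ with $\ell(\pi(y))=y$ whenever $u(\pi(y))\neq0$. Identify $\A^s$ with $L$, and consider the system of $m$ homogeneous equations
\[
x=\pi(\ell(x)+c),\qquad (x,c)\in\D(u)\times\A^s.
\]
Points of $(Y\cap\D(u))\times\{0\}$ satisfy it. Conversely, a solution has $x\in Y$, and applying $\ell$ to the system gives $c=0$. After clearing denominators, we see that the part of $Y_\Delta$ in $\D(u)\times\A^s$ is defined there by $m$ forms.

Proposition \ref{prop:union}, applied to $X\times\{0\}$ and $Y_\Delta$, shows that their union $Y_\Delta$ is defined by $m+t=N'-g$ forms.
\end{proof}

\section{Undecidability}
\label{s:undecidability}
Subsection \ref{ss:novikov} states Novikov's theorem in the form we need. Subsection \ref{ss:proof} combines it with the preceding bounds, and Subsection \ref{ss:degrees} records the consequence for degrees.

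\subsection{Recognizing balls}
\label{ss:novikov}
The following result is due to Novikov (see \cite{VKF,ChernavskyLeksine}). We recall its proof, because we need the stated dichotomy as well as the unrecognizability of the ball.

\begin{thm}
\label{thm:novikov}
There is a computable sequence $\Delta_1,\Delta_2,\ldots$ of connected triangulated PL $5$-manifolds with boundary such that each $\Delta_n$ is either a PL ball or not simply connected, and such that the set of $n$ for which $\Delta_n$ is a ball is not recursive.
\end{thm}

\begin{proof}
By the Adian--Rabin theorem \cite{Rabin}, triviality of a finitely presented group $G$ is undecidable. Since the abelianization is computable, this remains so for perfect groups. If $G$ is perfect, a finite presentation of its universal central extension $\tilde G$ can be computed from one of $G$ (see \cite{Bridson}). The group $\tilde G$ is trivial if and only if $G$ is, and $H_1(\tilde G)=H_2(\tilde G)=0$. By \cite{Kervaire}, every finitely presented group with $H_1=H_2=0$ is the fundamental group of a smooth homology $5$-sphere.

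For a simplicial complex, the property of being a closed PL $5$-manifold with the homology of a sphere and with fundamental group $\tilde G$ has a finite certificate. This consists of PL homeomorphisms from the vertex links to the boundary of a simplex, a computation of homology, and a sequence of Tietze transformations. An exhaustive search therefore finds such a complex. If $G$ is trivial, the complex is a PL sphere by the PL Poincar\'e theorem in dimension $5$. Now remove an open $5$-simplex. This does not change the fundamental group, and it turns a PL sphere into a PL ball \cite[Chapter 3]{RourkeSanders}.
\end{proof}

\subsection{Proof of Theorem \ref{thmintro:main}}
\label{ss:proof}
Replace each $\Delta_n$ by its barycentric subdivision. It is then a flag complex with more than $2(2^6-1)=126$ nonempty faces. Fix $g\geq3$ and put $b=12g$. From $n$ we can compute the ideal of each of the following cones $Z_n\subset\A^{N_n}$:
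\begin{enumerate}[a)]
\item the coordinate $b$-model of $\Delta_n$, whose ideal is an edge ideal (Example \ref{ex:coordinate});
\item the variety $Y_{\Delta_n}$, whose ideal is geometrically prime (Construction \ref{construction:pinching});
\item the $b$-model of Example \ref{ex:generic}, for any fixed $N_n=N\geq126b=1512g$.
\end{enumerate}
In each case Proposition \ref{prop:lower}, Theorem \ref{thm:upper} and Proposition \ref{prop:irreducible} give
\begin{equation}
\label{eqn:gap}
\begin{aligned}
\ara(Z_n)&\leq N_n-g &&\text{if $\Delta_n$ is a ball,}\\
\ara(Z_n)&\geq N_n-2 &&\text{otherwise.}
\end{aligned}
\end{equation}
By Theorem \ref{thm:novikov}, it suffices to show that each algorithm in question would decide which alternative holds.

For (i) and (ii), use (a) and (b) with $g=2C+3$. An integer within $C$ of $\ara(Z_n)$ is at most $N_n-C-3$ in the first alternative, and at least $N_n-C-2$ in the second.

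For (iii), use (c) with $g=3$, so that $1512g=4536$. Then $\ara(Z_n)\leq N-3$ if and only if $\Delta_n$ is a ball.

For (iv), use (c) with $N=1512g$. The returned integer is at most $(1+\epsilon)1511g$ in the first alternative, and at least $1512g-2$ in the second. As $1511\epsilon<1$, these ranges are disjoint when $g$ is large.

Finally, in cases (a) and (c) the upper bound in \eqref{eqn:gap} is achieved by homogeneous polynomials, while the lower bound holds for arbitrary polynomials. So \eqref{eqn:gap} also holds for the number of homogeneous equations, which proves the last assertion. \qed

\subsection{Degrees of equations}
\label{ss:degrees}
Let $D(N)$ be the least integer such that every edge ideal $I\subset\C[x_1,\ldots,x_N]$ is generated up to radical by $\ara(I)$ polynomials of degree at most $D(N)$. It is finite, since there are finitely many graphs on $N$ vertices.

\begin{cor}
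\label{cor:degrees}
The function $D$ is not bounded above by any computable function.
\end{cor}

\begin{proof}
Given $I$, $h$ and $\delta$, the existence of $h$ polynomials of degree at most $\delta$ having the same zeros as $I$ is a sentence in the first-order theory of algebraically closed fields of characteristic zero. This theory is decidable. A computable bound for $D$ would therefore make the arithmetical rank of edge ideals over $\C$ computable, contrary to Theorem \ref{thmintro:main}(i).
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{BPW26}

\bibitem[AB17]{AdiprasitoBenedetti}
K.~Adiprasito and B.~Benedetti.
\newblock Subdivisions, shellability, and collapsibility of products.
\newblock {\em Combinatorica}, 37:1--30, 2017. arXiv:1202.6606.

\bibitem[Bar08]{Barile}
M.~Barile.
\newblock Arithmetical ranks of Stanley--Reisner ideals via linear algebra.
\newblock {\em Comm. Algebra}, 36:4540--4556, 2008.

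\bibitem[BT10]{BarileTerai}
M.~Barile and N.~Terai.
\newblock Arithmetical ranks of Stanley--Reisner ideals of simplicial complexes with a cone.
\newblock {\em Comm. Algebra}, 38:3686--3698, 2010.

\bibitem[BPW26]{BPW}
M.~Batavia, V.~Pandey, and U.~Walther.
\newblock On the arithmetic rank and cohomological dimension of some residual intersections.
\newblock Preprint, arXiv:2610.25680, 2026.

\bibitem[Bri11]{Bridson}
M.~R. Bridson.
\newblock Decision problems and profinite completions of groups.
\newblock {\em J. Algebra}, 326:59--73, 2011.

\bibitem[BS90]{BrunsSchwanzl}
W.~Bruns and R.~Schw\"anzl.
\newblock The number of equations defining a determinantal variety.
\newblock {\em Bull. London Math. Soc.}, 22:439--445, 1990.

\bibitem[CL06]{ChernavskyLeksine}
A.~V. Chernavsky and V.~P. Leksine.
\newblock Unrecognizability of manifolds.
\newblock {\em Ann. Pure Appl. Logic}, 141:325--335, 2006.

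\bibitem[EE73]{EisenbudEvans}
D.~Eisenbud and E.~G. Evans, Jr.
\newblock Every algebraic set in $n$-space is the intersection of $n$ hypersurfaces.
\newblock {\em Invent. Math.}, 19:107--112, 1973.

\bibitem[Ham71]{Hamm}
H.~Hamm.
\newblock Lokale topologische Eigenschaften komplexer R\"aume.
\newblock {\em Math. Ann.}, 191:235--252, 1971.

\bibitem[KK14]{KapovichKollar}
M.~Kapovich and J.~Koll\'ar.
\newblock Fundamental groups of links of isolated singularities.
\newblock {\em J. Amer. Math. Soc.}, 27:929--952, 2014.

\bibitem[Ker69]{Kervaire}
M.~A. Kervaire.
\newblock Smooth homology spheres and their fundamental groups.
\newblock {\em Trans. Amer. Math. Soc.}, 144:67--72, 1969.

\bibitem[Kim11]{Kimura}
K.~Kimura.
\newblock Arithmetical rank of Cohen--Macaulay squarefree monomial ideals of height two.
\newblock {\em J. Commut. Algebra}, 3:31--46, 2011.

\bibitem[KT13]{KimuraTerai}
K.~Kimura and N.~Terai.
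\newblock Binomial arithmetical rank of edge ideals of forests.
\newblock {\em Proc. Amer. Math. Soc.}, 141:1925--1932, 2013.

\bibitem[Lyu84]{LyubeznikMonomial}
G.~Lyubeznik.
\newblock On the local cohomology modules $H^i_{\mathfrak a}(R)$ for ideals $\mathfrak a$ generated by monomials in an $R$-sequence.
\newblock In {\em Complete intersections}, Lecture Notes in Math. 1092, pages 214--220. Springer, 1984.

\bibitem[Lyu88]{LyubeznikBull}
G.~Lyubeznik.
\newblock The number of equations needed to define an algebraic set.
\newblock {\em Bull. Amer. Math. Soc.}, 19:273--276, 1988.

\bibitem[Rab58]{Rabin}
M.~O. Rabin.
\newblock Recursive unsolvability of group theoretic problems.
\newblock {\em Ann. of Math. (2)}, 67:172--194, 1958.

\bibitem[RS72]{RourkeSanders}
C.~P. Rourke and B.~J. Sanderson.
\newblock {\em Introduction to piecewise-linear topology}.
\newblock Springer, 1972.

\bibitem[Sim11]{Simpson}
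C.~Simpson.
\newblock Local systems on proper algebraic $V$-manifolds.
\newblock {\em Pure Appl. Math. Q.}, 7:1675--1759, 2011.

\bibitem[VKF74]{VKF}
I.~A. Volodin, V.~E. Kuznetsov, and A.~T. Fomenko.
\newblock The problem of discriminating algorithmically the standard three-dimensional sphere.
\newblock {\em Russian Math. Surveys}, 29(5):71--172, 1974.

\bibitem[Wal99]{Walther}
U.~Walther.
\newblock Algorithmic computation of local cohomology modules and the local cohomological dimension of algebraic varieties.
\newblock {\em J. Pure Appl. Algebra}, 139:303--321, 1999.

\bibitem[Yan00]{Yan}
Z.~Yan.
\newblock An \'etale analog of the Goresky--MacPherson formula for subspace arrangements.
\newblock {\em J. Pure Appl. Algebra}, 146:305--318, 2000.

\end{thebibliography}
\end{footnotesize}
\end{document}
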